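\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[utf8]{inputenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\RM}{\R\overline{\mathcal{M}}}
\newcommand{\ssp}{\mathfrak{s}}
\newcommand{\psp}{\mathfrak{p}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\tc}{\widetilde{c}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ob}{Ob}

\newtheorem{theo}{Theorem}
\newtheorem*{theon}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[The real Yau--Zaslow formula in all classes]{Real rational curves in non-primitive classes and the real Yau--Zaslow formula}
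\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Real rational curves, $K3$ surfaces, Welschinger invariants, multiple covers, moduli spaces of sheaves}
\subjclass[2020]{Primary: 14N35; Secondary: 53D45, 14J28, 14P25}

\begin{abstract}
We extend Cr\'etois's count of real rational curves in a loop of real $Spin$ symplectic $4$-manifolds with vanishing first Chern class to all homology classes, and prove that it is an integer once multiple covers are accounted for. We compute it for real $K3$ surfaces: it depends only on the square of the class and on the Euler characteristic of the real part, and not on the divisibility of the class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a closed $4$-manifold $X$ with an involution $c$, a loop $\Omega=(\omega_t)_{t\in S^1}$ of symplectic forms with vanishing first Chern class and $c^*\omega_t=-\omega_t$, and a class $d\in H_2(X,\Z)$ with $c_*d=-d$. A generic real almost complex structure has no rational curve in the class $d$, so Welschinger's invariants \cite{wel} carry no information. Such curves do appear along a loop $\gamma$ of structures. Cr\'etois \cite{cretois} used an oriented real $Spin$ structure $\ssp$ to give them signs, and proved that their count is a homotopy invariant of $\gamma$ when $d$ is primitive. On the twistor circle of a projective $K3$ surface, his count agrees up to sign with that of Kharlamov and R\u{a}sdeaconu \cite{kr}, who had computed it for primitive linear systems. He left the other classes open, expecting a rational invariant there.

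Over $\C$, the passage to arbitrary classes is the hard part of the Yau--Zaslow formula. The primitive case is due to Beauville \cite{beauville} and Bryan and Leung \cite{bl}, and divisibility two to Lee and Leung \cite{ll}. The general case was proved by Klemm, Maulik, Pandharipande and Scheidegger \cite{kmps} using mirror symmetry; see \cite{op} for recent work on multiple cover formulas. As far as we know, the existing results over $\R$, including the arithmetic formula of Pajwani and P\'al \cite{pp}, concern primitive classes only.

This paper treats all classes. The real Gromov--Witten theory of Farajzadeh Tehrani \cite{ft} and Georgieva and Zinger \cite{gz} provides a rational number $N_d^{\ssp}(\gamma)$, and we take this construction as known. Our first result describes these numbers by integers (see Theorem \ref{first}).

\begin{theon}
For all classes $d$ with $c_*d=-d$ there are integers $\chi_d^{\ssp}(\gamma)$, invariant under homotopies of $\gamma$ and $\Omega$, such that
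\[
N_d^{\ssp}(\gamma)=\sum_{kd'=d,\ k\text{ odd}}\frac{1}{k^2}\,\chi_{d'}^{\ssp}(\gamma).
\]
For primitive $d$ one recovers the count of Cr\'etois.
\end{theon}

Our second result is the real Yau--Zaslow formula for every divisibility (see Theorem \ref{second}, which covers all loops of complex structures).

\begin{theon}
Let $(X,c)$ be a real $K3$ surface, let $e_\R$ be the Euler characteristic of its real part, and let $\gamma$ be its twistor circle. Let $d\neq0$ be any class with $c_*d=-d$, and write $d^2=2g-2$. Then $\chi_d^{\ssp}(\gamma)$ is the coefficient $e_g$ of $x^g$ in
\begin{equation}\label{series}
\prod_{r\geq1}\big(1+(-x)^r\big)^{-e_\R}\prod_{s\geq1}\big(1-x^{2s}\big)^{-(24-e_\R)/2}.
\end{equation}
\end{theon}

For instance, every positive multiple of the fibre of a real elliptic $K3$ surface has invariant $e_\R$.

Both results come from a local formula (Theorem \ref{local}). On a holomorphic symplectic surface, the contribution of a real rational cycle, possibly reducible and non-reduced, is the Euler characteristic of the real locus of a moduli space of sheaves. This is a real, cycle by cycle form of a conjecture of Katz \cite{katz}. For integral curves over $\C$ it goes back to Fantechi, G\"ottsche and van Straten \cite{fgs} (see also \cite{zhao}), and for real nodal curves to \cite{kr}.

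We prove the local formula by alternating two operations. The first deforms a neighbourhood of the cycle by regluing, an idea of Pardon \cite{pardon}. The second passes to a cyclic cover of this neighbourhood, as Toda \cite{toda} does for Donaldson--Thomas invariants. Together they reduce any cycle to a multiple of a smooth rational curve. The factor $1/k^2$ that appears there is known from disc counting and from local real curves \cite{psw,gi}; we recompute it because we need its sign. The integrality for non-integrable structures follows the cluster method of Ionel and Parker \cite{ip}.

We do not compute $\chi_d^{\ssp}(\gamma)$ for loops which are not homotopic to loops of complex structures.

\section{Definition of the count}

\subsection{Real stable maps and their orientation}\label{orient}

In this subsection and the next, $X$ need not be compact. Almost complex structures are smooth, have vanishing first Chern class, and are real, that is $dc\circ J=-J\circ dc$. The prefix $\R$ denotes real loci.

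We view an oriented real $Spin$ structure $\ssp$ as a square root $L$ of the canonical bundle $K$, together with an antilinear lift $c_L$ of $c$ whose tensor square is the real structure of $K$ (see \cite[\S\S2.3 and 2.5]{cretois}). It follows $J$ along deformations and it orients $\R X$. A trivialization $\theta$ of $K$ with $c^*\theta=\overline\theta$ defines such a structure.

A real stable map is a stable map $u:\Sigma\to X$ of genus zero with an antiholomorphic involution $c_\Sigma$ such that $u\circ c_\Sigma=c\circ u$. The bundle $u^*L$ is trivial and $\Sigma$ is simply connected. Taking logarithms, one sees that $u^*L$ has a nowhere vanishing invariant section, unique up to sign and homotopy. Its square is a real trivialization $\theta_u$ of $u^*K$.

Let $\gamma=(J_t)$ be an oriented open path or loop, and let $\RM(\gamma)$ be the space of pairs $(t,u)$ with $u$ a nonconstant real $J_t$-holomorphic stable map. It has a Kuranishi structure of dimension zero without boundary, oriented as follows. Choose an auxiliary $Spin$ structure $\psp$ on $\R X$. Trivialize the real bundle $u^*TX$ compatibly with $\theta_u$ and $\psp$, and transport to it the orientation of the determinant of the standard operator on $\Sigma\times\C^2$. Combine this with the orientation of $\gamma$ and with Ceyhan's orientation \cite{ceyhan} of the moduli space of real rational curves with conjugate pairs of marked points. The result extends across the nodal strata; see \cite{ft,gz} and \cite[\S3.4]{cretois}.

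Let $q$ be the quadratic form of $\psp$ on $H_1(\R X,\Z/2)$ \cite{johnson}. For an immersed closed $1$-manifold $\alpha$ with transverse double points,
\begin{equation}\label{johnson}
q(\alpha)=\#\{\text{components}\}+\#\{\text{double points}\}+b(\alpha)\pmod 2,
\end{equation}
where $b(\alpha)$ counts the components whose tangent framing does not lift to $\psp$. The class $\R u=u_*[\R\Sigma]\in H_1(\R X,\Z/2)$ is locally constant on $\RM(\gamma)$. \emph{We multiply the orientation above by $(-1)^{q(\R u)}$.} Changing $\psp$ by $\xi\in H^1(\R X,\Z/2)$ multiplies both factors by $(-1)^{\xi(\R u)}$, so the product does not depend on $\psp$. One overall sign convention remains, which we fix in Proposition \ref{smoothcurve}.

We use the following standard properties of virtual counts \cite{fo,ft,gz}. Every compact open subset $\cK\subset\RM(\gamma)$ has a count $\#\cK\in\Q$, which changes sign with the orientation of $\gamma$.
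\begin{enumerate}
\item[(V1)] The count is additive over disjoint unions.
\item[(V2)] If $(\gamma_s)_{s\in[0,1]}$ is a homotopy and $\cK$ is compact and open in $\bigcup_s\RM(\gamma_s)$, then $\#\cK_0=\#\cK_1$.
\item[(V3)] The count is local. It is preserved when the maps of $\cK$ are lifted, with their automorphisms and orientations, through an equivariant covering of a neighbourhood of their images.
\item[(V4)] If $\cK$ is an orbifold whose tangent spaces are the kernels of the linearized operators, then $\#\cK$ is the Euler number of the bundle of cokernels.
\end{enumerate}

\subsection{Rational cycles}\label{cycles}

A rational cycle of $J$ is a nonzero finite sum $Z=\sum m_iC_i$, where $m_i>0$ and the $C_i$ are distinct images of simple $J$-holomorphic spheres. It need not be connected. Its \emph{length} is $\ell(Z)=\sum m_i$.

Let $\cZ(\gamma)$ be the space of pairs $(t,Z)$ with $Z$ a $c$-invariant rational cycle of $J_t$, topologized by the convergence of currents and of supports. Area is continuous on it. By Gromov's theorem it is therefore locally compact and metrizable, and the natural map $\RM(\gamma)\to\cZ(\gamma)$ is proper. The same holds for families of paths. If $Z_j\to Z$, then along a subsequence the components of $Z_j$ converge to nonzero cycles. Hence:
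\begin{enumerate}
\item[($*$)] $\ell(Z_j)\leq\ell(Z)$ for large $j$. If equality holds, then along a subsequence each component of $Z_j$ converges to a single component of $Z$, with multiplicity one.
\end{enumerate}

For a compact open set $U\subset\cZ(\gamma)$, let $N(U)$ be the count of the stable maps whose cycle lies in $U$. The set $U/k=\{(t,Z)\mid(t,kZ)\in U\}$ is compact and open, and is empty for large $k$. With $\mu$ the M\"obius function, put
\[
n(U)=\sum_{k\text{ odd}}\frac{\mu(k)}{k^2}\,N(U/k).
\]
Under a small deformation $\gamma_s$ of $\gamma$, the set $U$ extends to a compact open family $U_s$, and $N(U_s)$ and $n(U_s)$ are constant by (V2).

\subsection{Main result}

Let $(X,\Omega,c,\ssp)$ be as in the introduction, and let $\gamma$ be a loop of real almost complex structures, each tamed by some $\omega_t$. The cycles of class $d$ have bounded area, so they form a compact open set $\cZ_d(\gamma)$. Define
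\[
N_d^{\ssp}(\gamma)=N(\cZ_d(\gamma)),\qquad \chi_d^{\ssp}(\gamma)=n(\cZ_d(\gamma)).
\]

\begin{theo}\label{first}
Let $d\in H_2(X,\Z)$ be any class with $c_*d=-d$.
\begin{enumerate}
\item The numbers $N_d^{\ssp}(\gamma)$ and $\chi_d^{\ssp}(\gamma)$ are invariant under homotopies of $\gamma$ and $\Omega$. One has $N_d^{\ssp}(\gamma)=\sum k^{-2}\chi_{d'}^{\ssp}(\gamma)$, the sum being over the odd $k\geq1$ and the classes $d'$ with $kd'=d$ and $c_*d'=-d'$.
\item If $d$ is primitive, $\chi_d^{\ssp}(\gamma)$ is the count of \cite{cretois}, up to a universal sign.
\item The number $\chi_d^{\ssp}(\gamma)$ is an integer.
\end{enumerate}
\end{theo}

The first point is (V2) and M\"obius inversion. If $d$ is primitive and $\gamma$ is generic, the moduli space consists of finitely many simple curves, cut out transversally \cite[Lemma 2]{cretois}. Cr\'etois orients them by the recipe of \S\ref{orient}, using for each $u$ a $Spin$ structure on $\R X$ with $q(\R u)=0$ (compare \eqref{johnson} with \cite[Lemmas 5 and 10]{cretois}). This gives the second point. The third is proved in \S\ref{integrality}.

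\subsection{K3 surfaces}

Let $(X,c)$ be a real $K3$ surface. Define $e_g$ by the series \eqref{series}, with $e_g=0$ for $g<0$. Kharlamov and R\u{a}sdeaconu \cite{kr} proved that $e_g=e(\R X^{[g]})$, where $X^{[g]}$ is the Hilbert scheme of $g$ points. They also proved that $(-1)^ge_g$ is the Welschinger count in a generic primitive linear system of genus $g$. Here and below, $e$ is the Euler characteristic with compact supports. It is additive, and it satisfies the Fubini theorem for semialgebraic maps and for proper subanalytic maps \cite{viro}.

Let $\gamma=(I_t)$ be a loop of real \emph{complex} structures on $X$, with $I_t$ tamed by $\omega_t$. The structure $\ssp$ determines, up to positive factors, holomorphic $2$-forms $\sigma_t$ with $c^*\sigma_t=\overline{\sigma_t}$. For $d\neq0$ with $c_*d=-d$, the period $\int_d\sigma_t$ is purely imaginary. If it vanishes and $d^2\geq-2$, then $d$ or $-d$ is effective by the Riemann--Roch theorem. So for $d^2\geq-2$ the function $t\mapsto\int_d(\omega_t+\sigma_t)$ takes values in $\C^*$. Let $\deg_d(\gamma)$ be its winding number.

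\begin{theo}\label{second}
Let $\gamma$ be a loop of real complex structures as above, and let $d\neq0$ satisfy $c_*d=-d$ and $d^2=2g-2$. Then $\chi_d^{\ssp}(\gamma)=\deg_d(\gamma)\,e_g$ if $g\geq0$, and $\chi_d^{\ssp}(\gamma)=0$ if $g<0$.
\end{theo}

The twistor circle of a Ricci-flat K\"ahler form $\omega$ with $c^*\omega=-\omega$ is the loop with $\Re\sigma_t=\Re\sigma$ and $\omega_t+i\Im\sigma_t=\exp(it)(\omega+i\Im\sigma)$. It has $\deg_d=1$, which gives the second theorem of the introduction.

\subsection{Holomorphic symplectic surfaces}\label{holsympl}

Let $S$ be a complex surface, possibly non-compact, with an antiholomorphic involution $c$ and a holomorphic symplectic form $\sigma$ such that $c^*\sigma=\overline\sigma$. We use the oriented real $Spin$ structure defined by $\sigma$. Divisors are effective and compact.

\begin{lemma}\label{rigid}
The rational cycles of $S$ are isolated among its divisors.
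\end{lemma}

\begin{proof}
Let $B$ be a neighbourhood of a rational cycle $Z$ in the Douady space; for divisors, its topology is that of \S\ref{cycles}. A union of small discs transverse to the components of $Z$ defines a line bundle which is ample on $Z$. After shrinking $B$, the universal curve is thus projective over $B$, and is induced from a Hilbert scheme. In the latter, the curves with only rational components form a closed subvariety. Hence the rational cycles form an analytic subset of $B$.

If this subset had positive dimension, a family of rational curves would sweep out an open subset of $S$. We would get a holomorphic map of generic rank two from $\PP^1\times\Delta$ to $S$, with $\Delta$ a disc. The pullback of $\sigma$ would be a nonzero holomorphic $2$-form on $\PP^1\times\Delta$, and there is none.
\end{proof}

Let $Z$ be a real rational cycle, and let $\gamma=(J_t)$ be a path of almost complex structures near $Z$ such that $J_0$ is the given complex structure. Write $\sigma^t$ for the $(2,0)$-part of $\sigma$ with respect to $J_t$, and put $\kappa=\partial_t\sigma^t|_{t=0}$. This is a $(1,1)$-form depending linearly on $\dot J_0$, and $\int_Z\kappa$ is purely imaginary. We say that $\gamma$ is \emph{positive} at $Z$ if $\Im\int_Z\kappa>0$.

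If the $J_t$ are integrable, with holomorphic symplectic forms $\sigma_t$ and $\sigma_0=\sigma$, then $\sigma_t=f_t\sigma^t$ with $f_0=1$. In this case $\int_Z\kappa$ is the derivative of the period $\int_Z\sigma_t$. The next argument is in the spirit of Lee's family invariants \cite{lee}.

\begin{lemma}\label{positive}
If $\gamma$ is positive at $Z$, then $(0,Z)$ is isolated in $\cZ(\gamma)$, and $N(\{(0,Z)\})$ does not depend on $\gamma$.
\end{lemma}

\begin{proof}
Suppose that $(t_j,Z_j)\to(0,Z)$. For large $j$ the cycle $Z_j$ is homologous to $Z$, so $\int_{Z_j}\sigma=0$ and
\[
0=\int_{Z_j}\sigma^{t_j}=t_j\Big(\int_Z\kappa+o(1)\Big).
\]
Thus $t_j=0$, and $Z_j=Z$ by Lemma \ref{rigid}. This argument is uniform over compact families of positive paths. Since positivity is a convex condition on $\dot J_0$, any two positive paths are joined near $t=0$ by such a family, and (V2) applies.
\end{proof}

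We write $N(S,Z)$ and $n(S,Z)$ for the values of $N$ and $n$ on $\{(0,Z)\}$ along a positive path.

Call a sheaf $F$ on $S$ \emph{stable} if it is pure of dimension one with compact support, $\chi(F)=1$, and $\chi(F')\leq0$ for every proper subsheaf $F'$. This is equivalent to stability, and to semistability, for any polarization of the support. The stable sheaves whose Fitting support is a given divisor $Z$ form a projective scheme $M_Z$ \cite{simpson}. If $Z$ is real, $F\mapsto\overline{c^*F}$ is a real structure on $M_Z$.

\begin{theo}\label{local}
For every real rational cycle $Z$ on $S$, one has $n(S,Z)=e(\R M_Z)$.
\end{theo}

\section{Proof of the local formula}

Fix $(S,\sigma,c)$ and a real rational cycle $Z=\sum m_iC_i$. Both sides of the formula depend only on a neighbourhood of $Z$, so we shrink $S$ freely. Put
\[
\delta(S,Z)=n(S,Z)-e(\R M_Z).
\]

\subsection{Regluing a neighbourhood of a cycle}\label{regluing}

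Choose a finite $c$-invariant set $Y$ of non-real smooth points of the support of $Z$, meeting every component. Near each $y\in Y$ take coordinates in which $\sigma=dz\wedge dw$ and the support is $\{w=0\}$, using conjugate coordinates at conjugate points. Fix a large integer $r$. The vector field
\[
\sum_{j=1}^r a_j(y)\,z^{-j}\partial_w+b_j(y)\big(z^{-j}\partial_z+jz^{-j-1}w\,\partial_w\big)
\]
preserves $\sigma$. Cut out a small polydisc around $y$, and glue it back along a neighbourhood of a circle $\{|z|=\mathrm{const},\,w=0\}$ by the time one flow of this field.

Doing this at every $y\in Y$, we obtain a holomorphic family $(S_t,\sigma_t)_{t\in T}$ of symplectic surfaces. Its base $T$ is a small ball in the space of all the coefficients $a_j(y),b_j(y)$, and $S_0$ is a neighbourhood of $Z$. The involution $c$ extends to the family, acting on $T$ by conjugating the coefficients and exchanging $y$ with $c(y)$. After shrinking, the family is smoothly trivial, and equivariantly so over $\R T$.

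The periods $P_i(t)=\int_{[C_i]}\sigma_t$ are holomorphic. The derivative of $P_i$ at $0$ is given by the flux of the vector fields through the circles, so
\[
dP_i=\pm2\pi i\sum_{y\in Y\cap C_i}da_1(y).
\]
In particular \emph{the $dP_i$ are linearly independent}. Put $P=\sum m_iP_i$. Then $T_0=\{P=0\}$ is a smooth real hypersurface of the complex manifold $T$, in the sense that it is a complex hypersurface invariant under conjugation. We choose real coordinates $(t,\lambda)\in T_0\times\C$ on $T$ in which $P=i\lambda$.

\begin{lemma}\label{immersed}
Suppose that $Z$ is a multiple of an irreducible curve $C$. If $r$ is large, then for almost every small $t\in\R T_0$, every rational curve of $S_t$ close to $C$ as a cycle is immersed.
\end{lemma}

\begin{proof}
Let $\nu:\PP^1\to S$ be the normalization of $C$. Consider the pairs $(t,u)$ near $(0,\nu)$, with $t\in T$ and $u:\PP^1\to S_t$ holomorphic. A first order deformation of $(0,\nu)$ is a meromorphic section of $\nu^*TS$ whose polar parts along $Y$ are prescribed by the $a_j$ and $b_j$. All polar parts of order at most $r$ occur.

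For large $r$, the bundle $\nu^*TS(rY)$ has no $H^1$ and its sections generate $1$-jets. Hence the pairs form a complex manifold of dimension $\dim T+2$. The family is a product near the ramification points of $\nu$, and near each of them the triples $(t,u,z)$ with $du(z)=0$ form a manifold of dimension $\dim T+1$.

The fibres of the projection of this manifold to $T$ contain the three-dimensional orbits of reparameterization. So its image lies in a countable union of complex submanifolds of dimension at most $\dim T-2<\dim T_0$. These meet $\R T_0$ in a set of measure zero. Finally, by Gromov's theorem, the normalization of a rational curve close to $C$ is close to $\nu$ after reparameterization.
\end{proof}

\subsection{Moduli spaces of sheaves}\label{sheaves}

Let $B$ be a small invariant neighbourhood of $Z$ in the relative Douady space of the family $(S_t)_{t\in T}$ \cite{pourcin}. As in Lemma \ref{rigid}, the universal curve is induced from a Hilbert scheme. Pull back to $B$ the relative moduli space of stable sheaves with $\chi=1$, which is projective and carries a universal sheaf (see \cite[\S\S1 and 5]{simpson}). The Fitting support of this sheaf is a flat family of divisors. Let $M$ be the closed subspace over which it coincides with the universal curve.

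The map $M\to B$ is proper with fibres the spaces $M_{Z'}$, and $M$ represents the families of stable sheaves on the $S_t$ with Fitting support in $B$. We write $M_t$ for its fibre over $t\in T$. The following is a form of Mukai's smoothness theorem \cite{mukai}.

\begin{lemma}\label{smooth}
The map $M\times_TT_0\to T_0$ is smooth of relative dimension $Z^2+2$.
\end{lemma}

\begin{proof}
Let $F\in M_t$. It is simple and has compact support. Serre duality gives $\Ext^2(F,F)=\Hom(F,F)^*=\C$, and $\chi(F,F)=-Z^2$ gives $\dim\Ext^1(F,F)=Z^2+2$. By deformation theory, the germ of $M$ at $F$ is defined in $T\times\Ext^1(F,F)$ by a single equation.

The support of every sheaf of $M$ is a holomorphic curve homologous to $Z$. So the zero set of this equation is contained in the smooth hypersurface $\{P=0\}$. Being nonempty and of codimension at most one, it equals this hypersurface. Thus the equation vanishes identically over $T_0$.
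\end{proof}

The next lemma adapts an argument of Beauville \cite{beauville} (see also \cite{kr}).

\begin{lemma}\label{vanishing}
If a real divisor $W$ has a non-rational component, then $e(\R M_W)=0$.
\end{lemma}

\begin{proof}
Let $A\neq0$ be the Jacobian of the normalization of the support of $W$. The map $\Pic^0(W)\to A$ is onto, and its kernel is a connected commutative linear group, hence divisible. So it is onto on $p$-torsion points, and on invariant $p$-torsion points when $p$ is an odd prime. As $\R A$ contains a torus, there is an invariant class $G\in\Pic^0(W)$ of order $p$ whose pullback to the normalization $\nu:C'\to W$ of some component is nontrivial.

Tensoring by $G$ preserves stability and defines an action of $\Z/p$ on $\R M_W$. Suppose that $F\otimes G\cong F$. The bundle $\nu^*F/\text{torsion}$ has rank $h$ between $1$ and the multiplicity of this component. Taking determinants, we find that $\nu^*G^h$ is trivial, which is impossible if $p$ exceeds all the multiplicities. So the action is free, and every large prime divides $e(\R M_W)$.
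\end{proof}

Embed $B$ as a closed analytic subspace of a neighbourhood of the origin in $T\times\C^m$, with $Z$ at the origin. Let $\rho$ be the squared norm of the second coordinate. By Lemma \ref{rigid} and Sard's theorem, there is a small regular value $\epsilon>0$ of $\rho$ on $\R M_0$ such that $Z$ is the only rational cycle of $S_0$ with $\rho\leq\epsilon$.

For small $t\in\R T_0$, let $A_t$ be the set of real rational cycles of $S_t$ with $\rho\leq\epsilon$. It is compact and discrete, hence finite. Its elements tend to $Z$ as $t\to0$, because a limit of rational cycles is rational.

\begin{prop}\label{conservation}
For small $t\in\R T_0$, one has $\delta(S,Z)=\sum_{Z'\in A_t}\delta(S_t,Z')$.
\end{prop}

\begin{proof}
Let $\gamma_t$ be the path of complex structures $\lambda\mapsto S_{(t,\lambda)}$, with $\lambda$ real. Since $P=i\lambda$, it is positive at every element of $A_t$, and it has no cycle homologous to $Z$ for $\lambda\neq0$. As $t$ runs over a short segment from $0$, the sets $A_t$ therefore form a compact open family in the spaces $\cZ(\gamma_t)$. Hence $n(S,Z)=\sum_{A_t} n(S_t,Z')$.

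By Lemma \ref{smooth} and Ehresmann's theorem, the spaces $\R M_t\cap\{\rho\leq\epsilon\}$ are diffeomorphic compact manifolds with boundary. Apply the Fubini theorem to their maps to $B$. By Lemma \ref{vanishing}, their Euler characteristic is $\sum_{A_t}e(\R M_{Z'})$. For $t=0$ this sum is $e(\R M_Z)$.
\end{proof}

\subsection{Cyclic coverings}

Suppose that $S$ is connected, and let $a\in H^1(S,\Z)$ be a primitive class with $c^*a=\pm a$. Let $\pi:\tS\to S$ be the associated infinite cyclic covering, with deck transformation $\tau$ and symplectic form $\pi^*\sigma$. Every lift $\tc$ of $c$ satisfies $\tc\,\tau=\tau^{\pm1}\tc$, with the same sign.

Let $\Lambda$ be the finite set of connected divisors $\tZ$ on $\tS$ with $\pi_*\tZ=Z$, taken modulo $\tau$. Let $\R\Lambda$ consist of those which are invariant under some lift $\tc$. No nontrivial deck transformation preserves a compact divisor, so this lift is unique and is an involution. We use it as the real structure near $\tZ$. Put
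\[
\varepsilon(\tZ)=
\begin{cases}
(-1)^{(Z^2-\tZ^2)/2}&\text{if }c^*a=a,\\
1&\text{if }c^*a=-a.
\end{cases}
\]

\begin{prop}\label{covering}
One has $\delta(S,Z)=\sum_{\tZ\in\R\Lambda}\varepsilon(\tZ)\,\delta(\tS,\tZ)$.
\end{prop}

\begin{proof}
We prove this identity for each of the two terms of $\delta$.

\textbf{Stable maps.} The domain of a real stable map $u$ is simply connected. So $u$ has a lift $\widetilde u$, unique up to deck transformations, and $\widetilde u$ is real for a unique lift $\tc$. Lifting preserves automorphism groups, and a positive path lifts to a positive path. Use $\pi^*\psp$ on the fixed locus of $\tc$, with quadratic form $\widetilde q$. By (V3), the two counts differ only by the sign $(-1)^{q(\R u)+\widetilde q(\R\widetilde u)}$.

Represent $\R\widetilde u$ by a generic embedded $1$-manifold $\alpha$ in the fixed locus of $\tc$. By \eqref{johnson}, the exponent is the number of double points of $\pi(\alpha)$ modulo $2$. If $c^*a=-a$, then $\pi$ is injective on this fixed locus, and the number is zero. If $c^*a=a$, then $\tau$ commutes with $\tc$, and the number is
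\[
\sum_{j>0}\alpha\cdot\tau^j\alpha\equiv\sum_{j>0}\tZ\cdot\tau^j\tZ=\frac{Z^2-\tZ^2}{2}\pmod2,
\]
where $\tZ$ is the cycle of $\widetilde u$. The congruence holds because, after an equivariant perturbation, non-real intersection points come in pairs.

Hence $N(S,Z)=\sum\varepsilon(\tZ)N(\tS,\tZ)$. Apply this to each $Z/k$ with $k$ odd. Multiplying a lift by $k$ does not change $\varepsilon$, so $n(S,Z)=\sum\varepsilon(\tZ)n(\tS,\tZ)$.

\textbf{Sheaves.} Let $L_\lambda$ be the flat line bundle on $S$ with holonomy $\lambda^a$, for $\lambda\in\C^*$. Tensoring by $L_\lambda$ defines a holomorphic action of $\C^*$ on the manifold $M_0$. It preserves the fibres of $M_0\to B$ and is algebraic on $M_Z$. We first show, following \cite{toda}, that $\pi_*$ induces a homeomorphism
\begin{equation}\label{fixed}
\bigsqcup_{\tZ\in\Lambda}M_{\tZ}\longrightarrow M_Z^{\C^*}.
\end{equation}

Let $F$ be fixed. The pairs formed by $\lambda$ and an isomorphism $F\otimes L_\lambda\to F$ make up a complex Lie group which is a central extension of $\C^*$ by $\C^*$. Such an extension splits. A sheet of $\pi$ over a small open set trivializes all the $L_\lambda$ there, so the splitting gives a weight decomposition of $F$ on this set. Changing the sheet by $\tau$ shifts the weights by one. The summands of weight zero thus glue to a compactly supported sheaf $\tF$ with $\pi_*\tF=F$. It is stable because $F$ is.

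Conversely, if $\tF$ is stable, then $\pi_*\tF$ is invariant under the action. Its maximal destabilizing subsheaf, if there were one, would be invariant too, and would be the direct image of a destabilizing subsheaf of $\tF$. So $\pi_*\tF$ is stable. Since $\pi^*\pi_*\tF=\bigoplus_j\tau^j\tF$, it determines $\tF$ up to $\tau$. Thus \eqref{fixed} is a continuous bijection of compact spaces. It identifies the real fixed points with $\bigsqcup_{\R\Lambda}\R M_{\tZ}$.

If $c^*a=-a$, then $\overline{c^*L_\lambda}=L_{1/\overline\lambda}$, and the circle $S^1$ acts on $\R M_Z$. Its fixed points are those of $\C^*$. Hence $e(\R M_Z)=\sum e(\R M_{\tZ})$.

If $c^*a=a$, then $\overline{c^*L_\lambda}=L_{\overline\lambda}$, and $\R_{>0}$ acts on $\R M_Z$. Consider the semialgebraic map sending a point to its limit as $\lambda\to0$. At a fixed point $F=\pi_*\tF$, the weight decomposition of the tangent space to $M_0$ is
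\[
\Ext^1(F,F)=\bigoplus_j\Ext^1(\tF,\tau^j\tF).
\]
Serre duality exchanges the summands $j$ and $-j$, and the summand $j=0$ has dimension $\tZ^2+2$. So the positive weights span a space of dimension $h=(Z^2-\tZ^2)/2$.

Linearizing the action near $F$, compatibly with the real structure, we see that the points of $\R M_0$ which tend to $F$ form a copy of $\R^h$. They all lie in $M_Z$, since the support is constant along orbits. As $e(\R^h)=(-1)^h$, the Fubini theorem gives $e(\R M_Z)=\sum\varepsilon(\tZ)e(\R M_{\tZ})$.
\end{proof}

\subsection{Contribution of a smooth rational curve}

\begin{prop}\label{smoothcurve}
The overall sign in \S\ref{orient} can be chosen so that, for every smooth real rational curve $C\subset S$, one has $N(S,kC)=1/k^2$ for odd $k$ and $N(S,kC)=0$ for even $k$. With this choice, $\delta(S,kC)=0$ for all $k$.
\end{prop}

\begin{proof}
The form $\sigma$ identifies the normal bundle with $K_C$, and there is a real splitting $TS|_C=TC\oplus K_C$. A positive path gives a nonzero real class $\kappa\in H^1(C,K_C)$. The moduli space is the closed orbifold of real stable maps $f:\Sigma\to C$ of degree $k$. Since $H^1(f^*TC)=H^0(f^*K_C)=0$ and $f^*\kappa\neq0$, property (V4) applies with the obstruction bundle
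\[
\Ob=\R H^1(\Sigma,f^*K_C)\big/\R f^*\kappa .
\]
Choose a coordinate on $C$ in which $c$ is one of the involutions $c_\pm(w)=\pm1/\overline w$. We compute the Euler number by localization with respect to the rotations of $C$.

Consider a fixed locus whose maps have $m$ non-contracted components. The weight zero part of $H^1(\Sigma,f^*K_C)$ has a basis given by the pullbacks of $\kappa$ to these components. So the weight zero part of $\Ob$ is flat of rank $m-1$, with finite holonomy. If $m>1$, its rational Euler class vanishes and the locus does not contribute.

There remain the maps $f(z)=z^k$ with $c_\Sigma=c_\pm$, subject to the condition that $(\pm1)^k$ is the sign of $c$. Each has $k$ automorphisms. Trivialize $TC$ away from $0$ and $\infty$ by the rotation field. Then
\[
f^*TS=\OO(D)\oplus\OO(-D),\qquad D=k\cdot0+k\cdot\infty,
\]
and $\theta_f$ is the tautological trivialization of the determinant. If $\R C\neq\emptyset$, choose $\psp$ so that the resulting framing along $\R C$ lifts. By \eqref{johnson}, $q(\R C)=1$.

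Comparing with $\OO\oplus\OO$ through the Laurent coefficients at $0$, we find that the real index of $f^*TS$ is
\begin{equation}\label{index}
\R^2+\bigoplus_{j=1}^k\C z^{-j}-\bigoplus_{j=0}^{k-1}\C z^j.
\end{equation}
We claim that the orientation defined by $\theta_f$ and $\psp$ is the one given by $\R^2$ and the complex structures in \eqref{index}. Indeed, consider all the real bundles obtained from $\OO\oplus\OO$ by regluing around $0$ by a loop in $SL_2(\C)$, and around $\infty$ by the conjugate loop. Their index differs from $\R^2$ by a complex virtual vector space, so both orientations are defined continuously on this family. They agree for the constant loop, and $SL_2(\C)$ is simply connected. This proves the claim.

In \eqref{index}, the terms of weight zero and the term $\C z^{-1}$ cancel against the parameter of the path and the infinitesimal automorphisms of $(\Sigma,c_\Sigma)$. Up to positive factors this cancellation is the same for all $k$. It produces a sign $\epsilon_\pm$ depending only on $c_\Sigma=c_\pm$. Before the twist by $q$, the contribution of $f$ is therefore
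\[
\frac{\epsilon_\pm}{k}\,\frac{\prod_{j=1}^{k-1}j}{\prod_{j=2}^k(-j)}=\epsilon_\pm\frac{(-1)^{k-1}}{k^2}.
\]
The twist is $(-1)^k$ for $c_\Sigma=c_+$ and $1$ for $c_\Sigma=c_-$. Hence $k^2N(S,kC)$ is given by the table
\[
\begin{array}{c|cc}
 & k\text{ odd} & k\text{ even}\\ \hline
c=c_+ & -\epsilon_+ & -\epsilon_+-\epsilon_-\\
c=c_- & \epsilon_- & 0
\end{array}
\]

To compare the two signs, take $c=c_+$ and $k=2$. The extension $V$ of $\OO_C$ by $K_C$ defined by $\kappa$ is $\OO(-1)\oplus\OO(-1)$, with its standard real structure. So $\Ob=\R H^1(\Sigma,f^*V)$ is the sum of two copies of a real line bundle. It has an automorphism reversing its orientation, so its Euler number is zero. Thus $\epsilon_+=-\epsilon_-$. We fix the overall sign by $\epsilon_-=1$, and the first assertion follows.

M\"obius inversion now gives $n(S,C)=1$ and $n(S,kC)=0$ for $k>1$. On the other side, $M_C$ is the point $\OO_C$. For $k>1$ the space $M_{kC}$ is empty, since $(kC)^2+2<0$.
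\end{proof}

\subsection{Induction on the length - Proof of Theorem \ref{local}}

Suppose that there are pairs $(S,Z)$ with $\delta(S,Z)\neq0$, and let $\ell$ be the least length of such a cycle. Call a pair \emph{minimal} if $\delta(S,Z)\neq0$ and $\ell(Z)=\ell$.

Let $(S,Z)$ be minimal. By Proposition \ref{conservation}, for every small $t\in\R T_0$ there is a cycle $Z_t\in A_t$ with $\delta(S_t,Z_t)\neq0$. By ($*$), it has length $\ell$ and is minimal as well.

\emph{Every minimal cycle has irreducible support.} Suppose that $Z$ has at least two components. Then $dP_1$ is not proportional to $dP$, so $P_1$ does not vanish identically on $\R T_0$ near $0$. Choose a sequence $t\to0$ in $\R T_0$ with $P_1(t)\neq0$. By ($*$), along a subsequence some component of $Z_t$ converges to $C_1$. This component is holomorphic and homologous to $C_1$, so $P_1(t)=0$, a contradiction.

\emph{Some minimal cycle has immersed support.} By the previous step $Z=\ell C$ and $Z_t=\ell C_t$, where $C$ and $C_t$ are irreducible and $C_t\to C$. By Lemma \ref{immersed}, the curve $C_t$ is immersed for almost every $t$.

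Among the minimal pairs $(S,\ell C)$ with $C$ immersed, choose one for which the arithmetic genus of $C$ is least. By Proposition \ref{smoothcurve}, the curve $C$ is singular. Being immersed, it has several branches at each singular point, so $H^1(C,\Z)\neq0$. Shrink $S$ so that it retracts onto $C$, and choose a primitive class $a\in H^1(S,\Z)$ with $c^*a=\pm a$.

By Proposition \ref{covering}, some real lift $\tZ$ of $\ell C$ has $\delta(\tS,\tZ)\neq0$. The normalization of $C$ lifts to $\tS$, so every component of $\tZ$ is an immersed rational curve mapping birationally to $C$. In particular $\tZ$ has length $\ell$. It is thus minimal, and $\tZ=\ell\widetilde C$ with $\widetilde C$ irreducible. The map $\widetilde C\to C$ is not an isomorphism, since the covering has no section over $C$. So $\widetilde C$ has smaller arithmetic genus than $C$. This contradiction proves the theorem.\qed

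\section{Proof of the main results}

\subsection{K3 surfaces - Proof of Theorem \ref{second}}

Put $p(t)=\Im\int_d\sigma_t$. Each short arc of $\gamma$ is induced from a real Kuranishi family. By the local Torelli theorem, we may therefore perturb $\gamma$ among loops of real complex structures so that $p$ has only simple zeros. We may also move the surfaces at these zeros slightly within the wall $\int_d\sigma=0$.

If $d^2<0$, we make these surfaces very general in the wall, so that their Picard number is one. If $d^2\geq0$, we make them projective, as follows. The class of $\Re\sigma$ is invariant under $c$, while those of $\Im\sigma$ and of a suitable K\"ahler form are anti-invariant. Move $\Im\sigma$ within $d^\perp$ so that it spans a rational line. The anti-invariant classes orthogonal to it then form a rational subspace of $H^{1,1}$ containing a K\"ahler class.

The cycles of class $d$ occur only at the zeros $t_0$ of $p$. At such a zero, $\gamma$ or its reverse is positive at all of them, according to the sign of $p'(t_0)$. By Theorem \ref{local},
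\begin{equation}\label{crossing}
\chi_d^{\ssp}(\gamma)=\sum_{p(t_0)=0}\operatorname{sign}p'(t_0)\,E(t_0),\qquad E(t_0)=\sum_Ze(\R M_Z),
\end{equation}
where $Z$ runs over the real rational cycles of class $d$ on $(X,I_{t_0})$.

If $\int_d\omega_{t_0}\leq0$, there is no such cycle. If $d^2<-2$, every $M_Z$ is empty by Lemma \ref{smooth}. It remains to show that $E(t_0)=e_g$ when $d^2\geq-2$ and $\int_d\omega_{t_0}>0$. Indeed, \eqref{crossing} is then $e_g$ times the signed number of crossings of the positive real axis by $\int_d(\omega_t+\sigma_t)$, which is $\deg_d(\gamma)$. In this remaining case $d$ is effective.

If $d^2=-2$, the surface contains a single curve. It is smooth and rational of class $d$, so $E(t_0)=1=e_0$.

Let $d^2\geq0$. The line bundle $G$ of class $d$ has an antilinear lift of $c$ with square $\pm1$. Suppose first that the square is $-1$. Then $\R X$ is empty and $|G|$ has no real member, so $E(t_0)=0$. The cohomology groups of $G$ are quaternionic, so $\chi(G)=g+1$ is even. As $e_\R=0$ and $g$ is odd, $e_g=0$ too.

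Suppose now that $G$ is defined over $\R$. Let $M_d$ be the moduli space of stable sheaves with Mukai vector $(0,G,1)$. Lemma \ref{vanishing} and the Fubini theorem, applied to the support map $M_d\to|G|$, give $E(t_0)=e(\R M_d)$.

The Mukai vector is effective and geometrically primitive, and all semistable sheaves are stable. So $M_d$ is a nonempty smooth projective variety of dimension $2g$ over $\R$ \cite[Proposition 1.8]{frei}. Frei \cite[Theorem 2]{frei} proved that two smooth proper moduli spaces of stable sheaves of the same dimension on a $K3$ surface, over any field, have isomorphic \'etale cohomology groups as Galois representations. Hence complex conjugation has the same trace on the cohomology of $M_d$ and of $X^{[g]}$. By the Lefschetz formula, $e(\R M_d)=e(\R X^{[g]})=e_g$.\qed

\subsection{Integrality - Proof of Theorem \ref{first}}\label{integrality}

We return to the setting of \S\ref{orient}. An immersed real sphere $C$ has a normal bundle of degree $-2$. Its normal Cauchy--Riemann operator is therefore injective, with a one-dimensional cokernel on invariant sections (see \cite{wel}). Call $(t,C)$ \emph{regular} for $\gamma$ if the singularities of $C$ are transverse double points and $\dot J_t$ spans this cokernel.

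At a regular point, the linearization including the parameter $t$ is bijective on invariant sections and injective on anti-invariant ones. So every nearby path has exactly one sphere close to $(t,C)$, and this sphere is real and regular. By ($*$), its $\ell$-th multiple is the only cycle of length at least $\ell$ near $(t,\ell C)$.

\begin{lemma}\label{model}
Let $(0,C)$ be regular for $\gamma$. On a neighbourhood of $C$ there is a homotopy $(\gamma_s)_{s\in[0,1]}$ from $\gamma$, with $(0,C)$ regular for every $\gamma_s$, such that $\gamma_1(0)$ is integrable. Moreover, $\gamma_1(0)$ has a real holomorphic symplectic form which gives the same orientation as $\ssp$ to all real stable maps with image $C$.
\end{lemma}

\begin{proof}
Let $\nu:\PP^1\to X$ be the normalization, and take a nowhere vanishing invariant section $v$ of $\nu^*L$. After a homotopy near the preimages of the nodes, the two values of $v$ at each node are equal, or equal up to sign if the node has two real branches. Then $\theta=v^2$ descends to a real trivialization of $K$ along $C$.

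Let $u$ be a real stable map with image $C$. Since its domain is simply connected, $u^*\theta$ is the square of a section of $u^*L$, which is invariant or anti-invariant. The involution of the domain preserves a component or a node, and there this section is invariant by the choice of $v$. So $u^*\theta$ is homotopic to $\theta_u$.

Around the nodes choose equivariant smooth coordinates $(z,w)$ in which the branches are the axes, and such that $J_0=i$ and $\theta=dz\wedge dw$ at the origin. After a homotopy keeping $C$ holomorphic, these identities hold near the origin.

The form $\theta$ identifies the normal bundle of $\nu$ with $T^*\PP^1$. By the tubular neighbourhood theorem, $\nu$ extends to an equivariant immersion of a neighbourhood of the zero section of $T^*\PP^1$ into $X$ with two properties. Along the zero section, it is complex linear and pulls $\theta$ back to the canonical symplectic form. Near the preimages of the nodes, it is the linear symplectic chart given by the coordinates $(z,w)$. The complex structure and the symplectic form of $T^*\PP^1$ then descend to a neighbourhood of $C$, and agree with $J_0$ and $\theta$ along $C$.

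Join $J_0$ to this complex structure by real structures that are constant along $C$. We have now defined $\gamma_s(0)$ for all $s$. The cokernels form a line bundle over $[0,1]$. Choose the derivatives $\dot\gamma_s(0)$ to give a nowhere vanishing section of it, starting from $\dot\gamma(0)$.
\end{proof}

The last point of Theorem \ref{first} is the case $U=\cZ_d(\gamma)$ of the following.

\begin{prop}
The number $n(U)$ is an integer for every compact open set $U\subset\cZ(\gamma)$.
\end{prop}

\begin{proof}
We argue by induction on an upper bound $\ell$ for the length on $U$, for all $X$ and $\gamma$ at once. The case $\ell=0$ is empty. If $(t,C)$ is regular, call a compact open neighbourhood of $(t,\ell C)$ \emph{small} if it contains no other cycle of length at least $\ell$. By the induction hypothesis and (V1), all the small neighbourhoods of a point have the same value of $n$ modulo $\Z$.

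We use the standard transversality results for simple spheres (see \cite{wel} and the proofs of \cite[Lemmas 2 and 6]{cretois}). Real simple spheres occur in codimension one in the space of real structures. Non-real spheres, pairs of distinct real spheres, and real spheres that are not nodal occur in codimension at least two.

\textbf{Reduction to one curve.} Perturb $\gamma$ generically. This preserves $n(U)$ and, by ($*$), the bound on the length. Now every point of $U$ is a multiple of a regular curve. So $U$ is a countable compact metrizable space, and it has a basis of compact open sets. Its points of length $\ell$ form a closed discrete set, hence a finite one. By the induction hypothesis, we may assume that $U$ is a small neighbourhood of a point $(0,\ell C)$.

\textbf{The integrable end.} Take the homotopy of Lemma \ref{model}. For $\gamma_1$, regularity means that $\int_C\kappa\neq0$, so $\gamma_1$ or its reverse is positive at $\ell C$. Thus $U_1=\{(0,\ell C)\}$ is a small neighbourhood. By Theorem \ref{local}, $n(U_1)=\pm e(\R M_{\ell C})$ is an integer.

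\textbf{The homotopy.} Extend the range of $s$ slightly and perturb the family $J_{t,s}=\gamma_s(t)$ generically. The real simple spheres then form a $1$-manifold $\mathcal M$. Apart from their multiples, there are only countably many cycles.

The projection of $\mathcal M$ to the $(t,s)$-plane is an immersion at the immersed spheres, which are dense. So it is constant on no interval of $\mathcal M$. Since $\mathcal M$ has a countable basis of intervals, we can choose a small $\eta$ such that no interval is mapped into a line of slope $\eta$. Replace $\gamma_s$ by the path $t\mapsto J_{t,s+\eta t}$. Each space $\cZ(\gamma_s)$ is now a countable union of compact sets of dimension zero. By the sum theorem of dimension theory it has dimension zero, so it has a basis of compact open sets.

These perturbations can be taken arbitrarily small. Hence $(0,C)$ deforms to a continuous family of regular points $(t_s,C_s)$, and $U$ and $U_1$ deform to small neighbourhoods at $s=0$ and $s=1$ with the same values of $n$. For every $s$, the point $(t_s,\ell C_s)$ has a small neighbourhood, whose value of $n$ is a well defined element of $\Q/\Z$. A small neighbourhood deforms to small neighbourhoods for nearby $s$, so this element is locally constant by (V2). It vanishes at $s=1$, hence also at $s=0$.
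\end{proof}

\end{document}
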